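\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,latexsym}
\title{{\bf A metric description of the capacities associated with signed vector valued Riesz kernels}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teo}{Theorem}
\newtheorem{co}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma_\alpha}
\newcommand{\gam}{\gamma_{\alpha,+}}
\newcommand{\gaop}{\gamma_{\alpha,op}}
\newcommand{\Cw}{C_{\frac23(n-\alpha),\frac32}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to constants, the capacity associated with the kernel $x/|x|^{1+\al}$ in $\Rn$ whenever $\min(\al,n-\al)\le 11$, and so for all $0<\al<n$ if $n\le22$. For non-integer $\al$ it is comparable to the Riesz capacity $\Cw$, as conjectured. For integer $\al$ it is described by the $\beta$-numbers of Jones.
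\end{abstract}

\section{Introduction}

Let $n\ge2$, $0<\al<n$ and $K(x)=x/|x|^{1+\al}$. The capacity $\ga$ of a compact set $E\subset\Rn$ is
$$\ga(E)=\sup|\langle T,1\rangle|,$$
where $T$ ranges over the real distributions supported on $E$ for which each component of $K*T$ lies in the unit ball of $L^\infty(\Rn)$. Admitting only positive measures one gets the capacity $\gam$. Extending theorems of Tolsa \cite{T} on analytic capacity and of Volberg \cite{V} on Lipschitz harmonic capacity, Prat \cite{P} proved that
\begin{equation}\label{prat}
\ga(E)\le C\,\gam(E),\qquad 0<\al<n,
\end{equation}
and deduced that $\ga$ is semiadditive. Both sides of (\ref{prat}) depend on the cancellation of $K$. Our purpose is to replace the right hand side by a purely metric quantity.

For non-integer $\al$ the conjectured answer is
\begin{equation}\label{conj}
\ga(E)\approx\Cw(E),
\end{equation}
where $\Cw$ is the Riesz capacity of non-linear potential theory \cite{AH}. The lower bound for $\ga$ holds for all $\al$ by \cite{ENV1}, and the upper bound is stated as an open problem in \cite{P}. It was proved for $0<\al<1$ by Mateu, Prat and Verdera \cite{MPV}, by symmetrization. Jaye, Nazarov, Reguera and Tolsa \cite{JNRT} proved it for $n-1<\al<n$. They built on \cite{ENV2} and used a maximum principle which is not available when $\al<n-1$. As far as we know, for no non-integer $\al\in(1,n-1)$ was it known even that sets of finite $\al$-dimensional measure have zero capacity.

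For integer $\al$, (\ref{conj}) is false and flatness has to be taken into account. A description of $\ga$ by $\beta$-numbers is due to Azzam and Tolsa \cite{AT} in the plane, and to D\c{a}browski and Tolsa \cite{DT} for $\al=n-1$. For Ahlfors-David regular measures the related problem of David and Semmes was solved in \cite{NTV} in codimension one, and a solution in the remaining codimensions is given in the recent preprint \cite{O}. The measures relevant to $\ga$, however, satisfy no lower density bound.

For a positive measure $\mu$ put $\theta_\mu(x,r)=\mu(B(x,r))/r^\al$. If $\al\in\Z$, put also
$$\beta_\mu(x,r)^2=\inf_L\frac1{r^\al}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),$$
the infimum being over the affine $\al$-planes. To treat both cases together we set
$$\sigma_\mu=\begin{cases}\theta_\mu,&\al\notin\Z,\\ \beta_\mu^2,&\al\in\Z,\end{cases}
\qquad\qquad W_\mu(x)=\int_0^\infty\sigma_\mu(x,r)\,\theta_\mu(x,r)\,\frac{dr}r.$$
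For $\al\notin\Z$ this is the Wolff potential of $\mu$. Let $L_\al(E)$ be the set of positive measures supported on $E$ with $\theta_\mu(x,r)\le1$ for all $x$ and $r$.

\begin{teo}\label{main}
Assume that $\min(\al,n-\al)\le11$. Then, for every compact set $E\subset\Rn$,
\begin{equation}\label{mainineq}
\ga(E)\approx\sup\{\mu(E):\ \mu\in L_\al(E),\ W_\mu\le1\ \ \mu\mbox{-a.e.}\}.
\end{equation}
If moreover $\al\notin\Z$, then $\ga(E)\approx\Cw(E)$.
\end{teo}

The hypothesis holds for all $0<\al<n$ when $n\le22$. We do not obtain the whole conjecture: the range $11<\al<n-11$, which occurs for $n\ge23$, remains open.

The new ingredient is the following inequality, where $R\mu=K*\mu$. It involves no growth condition and no error term.

\begin{teo}\label{energy}
Assume that $\min(\al,n-\al)\le11$. If $\mu$ is a positive measure with density in ${\cal C}_0^\infty(\Rn)$, then
$$\int W_\mu\,d\mu\le C\int|R\mu|^2\,d\mu.$$
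\end{teo}

We record two consequences. The operator norm in the first one is defined in Section 2.

\begin{co}\label{operator}
Assume that $\min(\al,n-\al)\le11$. If $\mu\in L_\al(\Rn)$ and the $\al$-Riesz transform is bounded on $L^2(\mu)$, then for every ball $B$
$$\int_BW_{\mu|_B}\,d\mu\le C\,(1+\|R\|_{L^2(\mu)}^2)\,\mu(B).$$
\end{co}

\begin{co}\label{null}
Assume that $\min(\al,n-\al)\le11$ and $\al\notin\Z$. Then $\ga$ vanishes on compact sets of finite $\al$-dimensional Hausdorff measure. Moreover $\ga(\varphi(E))\approx\ga(E)$ for every bilipschitz map $\varphi$ of $\Rn$, with constants depending also on the bilipschitz constant.
\end{co}

We start, as Melnikov did \cite{Me}, by symmetrizing $K(y-x)\cdot K(z-x)$ over the three points. For $\al>1$ the result changes sign (see \cite{F,P2}). We show that it is nevertheless the symmetrization of a second kernel, positive definite in $(y,z)$ for fixed $x$, which controls a square function of $\mu$. This is done in physical space when $\al\le11$ and in frequency space when $n-\al\le11$. No maximum principle is used.

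Positive definiteness with one point frozen is the principle behind the three-point bounds of Bachoc and Vallentin \cite{BV} and of Cohn and Woo \cite{CW} in discrete geometry. The use of the Mellin transform to prove positivity is familiar from the work of Maz'ya and Eilertsen (see \cite{Ei}). Square functions were related to the energy $\int W_\mu\,d\mu$ in \cite{CPT,JNT}. The way in which integers appear in our last step, through the eigenvalues of a covariance matrix, goes back to moment arguments such as those of \cite{MP}.

The plan is as follows. In Section 2 we derive Theorem \ref{main} and the corollaries from Theorem \ref{energy}. Section 3 contains the symmetrization identity, and is the only place where the number $11$ plays a role. In Section 4 we deduce a square function estimate, and in Section 5 we prove Theorem \ref{energy}.

The letter $C$ and the symbols $\lesssim$, $\approx$ involve constants that depend only on $n$ and $\al$, unless otherwise indicated. Matrices and tensors carry the Hilbert-Schmidt norm, and $(t)_l=t(t+1)\cdots(t+l-1)$.

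\section{Proof of Theorem \ref{main} and of the corollaries}

Write $R_\ep\mu(x)=\int_{|x-y|>\ep}K(x-y)\,d\mu(y)$. Let $\|R\|_{L^2(\mu)}$ be the supremum over $\ep>0$ of the norms of the operators $f\mapsto R_\ep(f\mu)$ on $L^2(\mu)$, and let $\gaop(E)$ be the supremum of $\mu(E)$ over the measures $\mu\in L_\al(E)$ with $\|R\|_{L^2(\mu)}\le1$. We use three known results.

\begin{enumerate}
\item[(A)] For $0<\al<n$ one has $\ga\approx\gam\approx\gaop$ \cite[Theorem 1 and Section 2]{P}.
\item[(B)] If $\al\notin\Z$ and $\mu\ne0$ is supported on $E$, then
$$\mu(E)^{3/2}\Big(\int W_\mu\,d\mu\Big)^{-1/2}\lesssim\Cw(E)\lesssim\ga(E).$$
The first estimate is Wolff's inequality together with the dual definition of capacity \cite[Chapters 2 and 4]{AH}. The second is from \cite{ENV1}.
\item[(C)] If $\al\in\Z$, $\mu\in L_\al(\Rn)$ is finite, and $\int_B\int_0^{r(B)}\beta_\mu^2\,\theta_\mu\,\frac{dr}r\,d\mu\le\mu(B)$ for all balls $B$, then $\|R\|_{L^2(\mu)}\le C$ \cite[Theorem 1]{G}.
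\end{enumerate}

We first show that, for a compactly supported $\mu\in L_\al(\Rn)$,
\begin{equation}\label{general}
\int W_\mu\,d\mu\lesssim\sup_{\ep>0}\int|R_\ep\mu|^2d\mu+\mu(\Rn).
\end{equation}
Let $\chi\in{\cal C}_0^\infty(B(0,1))$ be even and non-negative, with integral $1$. Put $\chi_\ep=\ep^{-n}\chi(\cdot/\ep)$ and $\mu_\ep=\chi_\ep*\mu$. For $|h|\le\ep$ one has
$$|(K*\chi_\ep)(y+h)-K(y)1_{\{|y|>\ep\}}|\lesssim\ep\,(\ep+|y|)^{-\al-1}.$$
By the growth of $\mu$ it follows that $|R\mu_\ep(x+h)|\le|R_\ep\mu(x)|+C$. Hence $\int|R\mu_\ep|^2d\mu_\ep$ is controlled by the right hand side of (\ref{general}).

On the other hand, if $|h|\le\ep\le r$, then
$$\theta_{\mu_\ep}(x+h,3r)\gtrsim\theta_\mu(x,r),\qquad\sigma_{\mu_\ep}(x+h,3r)\gtrsim\sigma_\mu(x,r).$$
For $\al\in\Z$ the second estimate uses $\chi_\ep*\dist(\cdot,L)^2\ge\dist(\cdot,L)^2$, which is Jensen's inequality. Therefore
$$\iint_\ep^\infty\sigma_\mu\,\theta_\mu\,\frac{dr}r\,d\mu\lesssim\int W_{\mu_\ep}\,d\mu_\ep.$$
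Applying Theorem \ref{energy} to $\mu_\ep$ and letting $\ep\to0$ we get (\ref{general}). Corollary \ref{operator} is (\ref{general}) for the measure $\mu|_B$.

Denote by $\kappa(E)$ the supremum in (\ref{mainineq}). By (A) there is $\mu\in L_\al(E)$ with $\|R\|_{L^2(\mu)}\le1$ and $\mu(E)\gtrsim\ga(E)$. By (\ref{general}) and Chebyshev's inequality, $W_\mu\le C$ on a Borel set $F$ with $\mu(F)\ge\mu(E)/2$. Since $W_\mu$ is monotone and homogeneous of degree $2$ in $\mu$, a fixed multiple of $\mu|_F$ is admissible for $\kappa(E)$. Thus $\ga(E)\lesssim\kappa(E)$.

Conversely, if $\al\notin\Z$, then (B) gives $\kappa(E)\lesssim\Cw(E)\lesssim\ga(E)$. If $\al\in\Z$, then (C) and (A) give $\kappa(E)\lesssim\gaop(E)\lesssim\ga(E)$. This proves Theorem \ref{main}.

Finally, let $\al\notin\Z$. The capacity $\Cw$ vanishes on sets of finite $\al$-dimensional measure \cite[Section 5.1]{AH}. A bilipschitz map changes $\kappa$ by a bounded factor, as one sees by taking image measures. Corollary \ref{null} follows.\qed

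\section{Symmetrization of Riesz kernels}

Let $y,z$ be linearly independent vectors in a Euclidean space. To the triangle with vertices $0,y,z$ we attach the numbers
$$a=|y-z|,\quad b=|y|,\quad c=|z|,\quad p=y\cdot z,\quad u=\frac p{bc},$$
and $p'=b^2-p$, $p''=c^2-p$. Thus $p$, $p'$, $p''$ are the scalar products of the two edges issuing from $0$, $y$, $z$ respectively, and
$$a^2=p'+p'',\qquad b^2=p+p',\qquad c^2=p+p''.$$
The sum of a kernel over the three vertices is
$$\Sym H(y,z)=H(y,z)+H(z-y,-y)+H(-z,y-z).$$
The kernel to be symmetrized is $y\cdot z/(|y||z|)^{1+s}=u\,(bc)^{-s}$. Our building blocks are the positive definite kernels
$$E_m^s(\xi)=\frac{(2u)^m}{m!}\,\Gamma\Big(\frac{m+s+i\xi}2\Big)\Gamma\Big(\frac{m+s-i\xi}2\Big)\,b^{-s-i\xi}\,c^{-s+i\xi},$$
where $m\ge0$ is an integer and $\xi\in\R$. In this section constants depend on $s$.

\begin{lemma}\label{sym}
Let $0<s\le11$. There are even functions $\Omega_m$, $m\ge0$, with
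\begin{equation}\label{bounds}
\frac{\xi^2}{(1+m+|\xi|)^{10}}\lesssim\Omega_m(\xi)\lesssim\frac{\xi^2}{(1+m)^{(s+3)/2}},
\end{equation}
such that the kernel $H_s=\sum_{m\ge0}\int_\R\Omega_m(\xi)E^s_m(\xi)\,d\xi$ satisfies
\begin{equation}\label{symid}
\Sym H_s=\Sym\big(u\,(bc)^{-s}\big).
\end{equation}
\end{lemma}

We shall use the classical formula
\begin{equation}\label{cosh}
(2\cosh v)^{-\lambda}=\frac1{4\pi\Gamma(\lambda)}\int_\R\Big|\Gamma\Big(\frac{\lambda+i\xi}2\Big)\Big|^2e^{-i\xi v}\,d\xi,\qquad\lambda>0.
\end{equation}
Differentiating twice at $v=0$ gives $\int\xi^2|\Gamma(\frac{\lambda+i\xi}2)|^2d\xi=4\pi\,2^{-\lambda}\Gamma(\lambda+1)$. So the upper bound in (\ref{bounds}) implies
\begin{equation}\label{abs}
\int_\R\Omega_m(\xi)\,|E_m^s(\xi)|\,d\xi\lesssim(1+m)^{(s-3)/2}\,|u|^m\,(bc)^{-s}.
\end{equation}
In particular the series defining $H_s$ converges absolutely.

\subsection{A polynomial identity}

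For $2\le k\le5$ set $g_k=4k\,p'p''+2pa^2-(k-1)a^4$, and let
$$P_2=1,\quad P_3=10u^3,\quad P_4=40u^4-20u^2+2,\quad P_5=16u^5-14u^3+4u.$$

\begin{lemma}\label{poly}
With $T_k=a^{10-2k}\,(bc)^kP_k(u)\,g_k$ one has
$$\Sym(T_2+T_3+T_4+T_5)=10\,\Sym(p\,a^{12}).$$
\end{lemma}

{\em Proof.} Both sides are symmetric polynomials in $p,p',p''$, homogeneous of degree $7$, so we may assume $p+p'+p''=1$. Put $e=pp'+p'p''+p''p$ and $f=pp'p''$. Then
$$a^2=1-p,\qquad b^2c^2=p^2+e,\qquad p'p''=e-p(1-p),$$
so each $T_k$ is a polynomial in $p$ and $e$. Symmetrizing replaces $p^j$ by the power sum $s_j$. These are given by $s_0=3$, $s_1=1$, $s_2=1-2e$ and $s_j=s_{j-1}-es_{j-2}+fs_{j-3}$. The resulting coefficients are as follows.
$$\begin{array}{l|rrrrrrr}
 & e & e^2 & e^3 & f & ef & e^2f & f^2\\ \hline
\Sym T_2 & -2 & 14 & -6 & 2 & -36 & 6 & 22\\
\Sym T_3 & 0 & 0 & 0 & 0 & 60 & -40 & -100\\
\Sym T_4 & 0 & 32 & -128 & 0 & 168 & -112 & -440\\
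\Sym T_5 & 12 & -96 & 184 & 108 & -432 & 216 & 408\\ \hline
\Sym(pa^{12}) & 1 & -5 & 5 & 11 & -24 & 7 & -11
\end{array}$$
The first four rows add up to ten times the last one.\qed

\subsection{Proof of Lemma \ref{sym} for $s=11$}

Put $v=\log(b/c)$. Then
$$2\cosh v-2u=\frac{a^2}{bc},\qquad 2\cosh v=\frac{a^2+2p}{bc},\qquad 2\sinh v=\frac{p'-p''}{bc}.$$
Since $(p'-p'')^2=a^4-4p'p''$, differentiation with $u$ fixed gives
$$-\frac1{k-1}\,\partial_v^2\,(2\cosh v-2u)^{1-k}=\frac{(bc)^{k-1}g_k}{a^{2k+2}}.$$
Dividing the identity of Lemma \ref{poly} by $10(abc)^{12}$, we see that (\ref{symid}) holds for $s=11$ with
\begin{equation}\label{h11}
H_{11}=-\frac{(bc)^{-11}}{10}\sum_{k=2}^5\frac{P_k(u)}{k-1}\,\partial_v^2\,(2\cosh v-2u)^{1-k}.
\end{equation}

It remains to expand this kernel. By the binomial series and (\ref{cosh}),
$$-\frac{\partial_v^2\,(2\cosh v-2u)^{1-k}}{k-1}=\frac1{4\pi(k-1)!}\sum_{j\ge0}\frac{(2u)^j}{j!}\int_\R\xi^2\Big|\Gamma\Big(\frac{k-1+j+i\xi}2\Big)\Big|^2e^{-i\xi v}d\xi.$$
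Multiply by a monomial $u^{k-2l}$ of $P_k$ and put $m=j+k-2l$, so that $k-1+j=m-1+2l$. Write
$$m^{[d]}=m(m-1)\cdots(m-d+1),\qquad X_l=(m-1+2l)^2+\xi^2.$$
Then $u^{k-2l}(2u)^j/j!=2^{2l-k}m^{[k-2l]}(2u)^m/m!$, and
$$\Big|\Gamma\Big(\frac{m-1+2l+i\xi}2\Big)\Big|^2=\frac{4^{6-l}}{X_l\cdots X_5}\,\Big|\Gamma\Big(\frac{m+11+i\xi}2\Big)\Big|^2.$$
Hence $H_{11}=\sum_m\int\omega_m(\xi)E_m^{11}(\xi)\,d\xi$, where the monomial $u^{k-2l}$ of $P_k$ contributes to $\omega_m$ its coefficient times
$$\frac{4^6}{40\pi}\cdot\frac{\xi^2}{X_0\cdots X_5}\cdot\frac{m^{[k-2l]}\,X_0\cdots X_{l-1}}{2^k(k-1)!}.$$
Adding up, we get $\omega_m=\dfrac4{15\pi}\,\dfrac{\xi^2\,Q}{X_0\cdots X_5}$, with
\begin{align*}
2Q={}&192X_0+480m^{[3]}+320m^{[4]}-160m^{[2]}X_0+16X_0X_1\\
&+16m^{[5]}-14m^{[3]}X_0+4mX_0X_1.
\end{align*}
As $X_1=X_0+4m$, this reads $Q=AX_0^2-BX_0+D$, where
\begin{gather*}
A=2(m+4),\qquad B=7m^3+51m^2-98m-96,\\
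D=8m(m-1)(m-2)(m^2+13m-18).
\end{gather*}

We claim that $Q\gtrsim X_0$. For $m=0,1,2$ we have $D=0$ and $-B=96,\,136,\,32$, so the claim is clear. For $m=t+3$ with $t\ge0$,
$$4AD-B^2=15t^6+452t^5+2566t^4+592t^3-11057t^2+5580t+14076.$$
This is positive for $t\le1$ because of the constant term, and for $t\ge2$ because then $2566t^2+592t\ge11448$. So $2\sqrt{AD}-B$ is positive for all $m\ge3$, and it tends to infinity with $m$. Since $Q\ge(2\sqrt{AD}-B)X_0$, the claim follows.

We also have $Q\lesssim(1+m)X_0X_1$, because $X_0\ge(m-1)^2$ and $D=0$ for $m\le2$. Consequently
\begin{equation}\label{omega}
\xi^2(1+m+|\xi|)^{-10}\lesssim\omega_m(\xi)\lesssim\xi^2(1+m)^{-7},
\end{equation}
which is (\ref{bounds}) for $s=11$.\qed

\subsection{Proof of Lemma \ref{sym} for $s<11$}

Put $j=11-s$ and define
\begin{equation}\label{Omega}
\Omega_m=\frac{\Gamma(6)^2}{\Gamma(\frac{s+1}2)^2}\,\sum_{l\ge0}\frac{(j/2)_l}{l!}\,\omega_{m+2l}.
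\end{equation}
All terms are non-negative, and the one with $l=0$ gives the lower bound in (\ref{bounds}). Since $(j/2)_l/l!\lesssim(1+l)^{j/2-1}$, (\ref{omega}) yields $\Omega_m\lesssim\xi^2(1+m)^{j/2-7}$, which is the upper bound.

To prove (\ref{symid}), assume first that $1<s<10$, so that $1<j<10$. Fix $y,z$. We apply the case $s=11$ to the vectors $\tilde y=(y,y')$ and $\tilde z=(z,z')$, with $y',z'\in\R^2$, and integrate against
$$d\lambda=|\det(y',z')|^{j-2}\,dy'\,dz'.$$
This measure is invariant under $(y',z')\mapsto(z'-y',-y')$, so the integration commutes with $\Sym$.

Let us check absolute convergence. By (\ref{abs}),
$$\sum_m\int\omega_m|E_m^{11}|\,d\xi\lesssim(bc)^{-11}(1-u^2)^{-5}\le(b^2c^2-p^2)^{-11/2},$$
and the last expression also dominates $|u|(bc)^{-11}$. For $\tilde y,\tilde z$ it equals $\det(G+M^tM)^{-11/2}$, where $G$ is the Gram matrix of $y,z$ and $M$ has columns $y',z'$. A linear change of variables reduces us to $G=I$. In terms of the singular values of $M$, the integral against $\lambda$ is then a multiple of
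$$\int_0^\infty\!\!\int_0^\infty\frac{(t_1t_2)^{j-2}\,|t_1^2-t_2^2|}{(1+t_1^2)^{11/2}(1+t_2^2)^{11/2}}\,dt_1dt_2,$$
which is finite for $1<j<10$.

We may therefore integrate term by term. Let $Y=|y'|^2$, $Z=|z'|^2$, and let $\phi$ be the angle between $y'$ and $z'$. In these variables $d\lambda$ is a multiple of $(YZ)^{j/2-1}(\sin\phi)^{j-2}\,dY\,dZ\,d\phi$. With $\zeta=(m+11+i\xi)/2$,
$$E_m^{11}(\xi)(\tilde y,\tilde z)=\frac{2^m(p+\sqrt{YZ}\cos\phi)^m}{m!}\,\frac{\Gamma(\zeta)}{(b^2+Y)^{\zeta}}\,\frac{\Gamma(\bar\zeta)}{(c^2+Z)^{\bar\zeta}}.$$
Expand the $m$-th power. With respect to the weight $(\sin\phi)^{j-2}$, the odd powers of $\cos\phi$ have mean zero and $\cos^{2l}\phi$ has mean $(1/2)_l/(j/2)_l$. Moreover
$$\int_0^\infty\frac{\Gamma(\zeta)\,Y^{l+j/2-1}}{(b^2+Y)^\zeta}\,dY=\Gamma(l+j/2)\,\Gamma(\zeta')\,b^{-2\zeta'},\qquad\zeta'=\frac{m-2l+s+i\xi}2.$$
Using $4^l(1/2)_l/(2l)!=1/l!$ we obtain
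\begin{equation}\label{descent}
\int E_m^{11}(\xi)(\tilde y,\tilde z)\,d\lambda=C_j\sum_{0\le l\le m/2}\frac{(j/2)_l}{l!}\,E^s_{m-2l}(\xi)(y,z),
\end{equation}
where $C_j>0$ depends only on $j$. Note that $E_1^s(0)=2\Gamma(\frac{s+1}2)^2u(bc)^{-s}$. So (\ref{descent}) shows that the integration turns $u(bc)^{-11}$ and $H_{11}$ into $u(bc)^{-s}$ and $H_s$, both multiplied by $C_j\Gamma(\frac{s+1}2)^2/\Gamma(6)^2$. This proves (\ref{symid}) for $1<s<10$.

Finally, for a fixed triangle both sides of (\ref{symid}) are analytic in the strip $0<\operatorname{Re}s<11$. Indeed, (\ref{Omega}) is analytic in $s$ and is $O(\xi^2)$, uniformly in $m$ and locally uniformly in $s$. By the Cauchy-Schwarz inequality and (\ref{cosh}), $\int\xi^2|E_m^s|\,d\xi\lesssim(1+m)^{11}|u|^m$ locally uniformly in $s$, with a constant depending on the triangle. Since $|u|<1$, the series for $H_s$ converges locally uniformly. Hence (\ref{symid}) holds for all $0<s<11$.\qed

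\section{A square function estimate}

From now on $\min(\al,n-\al)\le11$ and $d\mu=\rho\,dx$, with $0\le\rho\in{\cal C}_0^\infty(\Rn)$ not identically zero. For $x,w,X\in\Rn$ and $r>0$ define
$$U(X,r)=\frac1{r^\al}\int e^{-|y-X|^2/2r^2}d\mu(y),\qquad S_x(w,r)=r\,\frac{\partial}{\partial r}\big[U(x+rw,r)\big].$$

\begin{lemma}\label{square}
We have
$$\iint_0^\infty\!\!\int_{\Rn}\big(|S_x|^2+|\nabla_wS_x|^2\big)\,e^{-|w|^2/2}\,dw\,\frac{dr}r\,d\mu(x)\lesssim\int|R\mu|^2d\mu.$$
\end{lemma}

{\em Proof.} We treat two cases in parallel.
\begin{enumerate}
\item If $\al\le11$, set $s=\al$ and $f_x(y)=\rho(x+y)$.
\item Otherwise set $s=n-\al\le11$ and $f_x(y)=e^{ix\cdot y}\hat\rho(y)$, where $\hat\rho(y)=\int e^{-ix\cdot y}d\mu(x)$.
\end{enumerate}
In both cases $0<s<n$, and the functions $f_x$, $x\in\operatorname{supp}\mu$, form a bounded subset of the Schwartz class. The Fourier transform of $K$ is a non-zero multiple of $y/|y|^{1+n-\al}$. So in both cases there is a constant $C_0>0$ such that
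$$\int|R\mu|^2d\mu=C_0\iint u\,(bc)^{-s}\,\Psi(y,z)\,dy\,dz,\qquad\Psi(y,z)=\int f_x(y)\overline{f_x(z)}\,d\mu(x).$$
The function $\Psi$ equals $\int\rho(x)\rho(x+y)\rho(x+z)\,dx$ in the first case and $\hat\rho(y)\hat\rho(z-y)\hat\rho(-z)$ in the second. Either way it is invariant under the measure preserving map $(y,z)\mapsto(z-y,-y)$.

The mean of $|u|^m$ over the directions of $y$ is $O((1+m)^{-(n-1)/2})$. Thus (\ref{abs}) and $s<n$ give
$$\sum_m\iiint\Omega_m\,|E_m^s|\,|f_x(y)f_x(z)|\,d\xi\,dy\,dz<\infty,$$
uniformly for $x\in\operatorname{supp}\mu$. By Lemma \ref{sym} we may replace $u(bc)^{-s}$ by $H_s$ and integrate term by term. This gives the identity
\begin{equation}\label{identity}
\int|R\mu|^2d\mu=C_0\int\sum_{m\ge0}\int_\R\Omega_m(\xi)\,k_m(x,\xi)\,d\xi\,d\mu(x),
\end{equation}
where
$$k_m=\frac{2^m}{m!}\Big|\Gamma\Big(\frac{m+s+i\xi}2\Big)\Big|^2|M_m|^2,\qquad M_m=\int\Big(\frac y{|y|}\Big)^{\otimes m}\frac{f_x(y)}{|y|^{s+i\xi}}\,dy.$$
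All the terms in (\ref{identity}) are non-negative. We fix $x$ in the rest of the proof.

Contracting two indices of $M_{m+2}$ gives $M_m$, so that $|M_m|^2\le n|M_{m+2}|^2$. Hence
$$\big((m+s)^2+\xi^2\big)\,k_m\le n(m+1)(m+2)\,k_{m+2}.$$
Using this five times, and then the lower bound in (\ref{bounds}), we get
\begin{equation}\label{shift}
\xi^2k_m\lesssim(1+m)^{20}\,\Omega_{m+10}\,k_{m+10}.
\end{equation}

Consider now the Gaussian moments
$$N_m(\tau)=\frac1{\tau^s}\int\Big(\frac y\tau\Big)^{\otimes m}e^{-|y|^2/\tau^2}f_x(y)\,dy,\qquad\nu_m(\tau)=\tau N_m'(\tau).$$
Both are $O(\min(\tau^{-s},\tau^{n-s}))$, and
$$\int_0^\infty N_m(\tau)\,\tau^{-i\xi}\,\frac{d\tau}\tau=\frac12\,\Gamma\Big(\frac{m+s+i\xi}2\Big)M_m.$$
By Plancherel's theorem and (\ref{shift}), the function
$$J(\tau)=\sum_{m\ge0}\frac{(3/2)^m}{m!}\,|\nu_m(\tau)|^2$$
satisfies
$$\int_0^\infty J(\tau)\,\frac{d\tau}\tau=\frac1{8\pi}\sum_m\Big(\frac34\Big)^m\int\xi^2k_m\,d\xi\lesssim\sum_m\int\Omega_mk_m\,d\xi.$$
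In view of (\ref{identity}), it remains to show that
\begin{equation}\label{J}
\int\big(|S_x(w,r)|^2+|\nabla_wS_x(w,r)|^2\big)\,e^{-|w|^2/2}dw\lesssim J(\tau),
\end{equation}
with $\tau=\sqrt2\,r$ in the first case and $\tau=1/r$ in the second.

In the first case we expand $e^{w\cdot y/r}$ in a power series and find
$$S_x(w,r)=2^{\al/2}e^{-|w|^2/2}\sum_m\frac{2^{m/2}}{m!}\,\langle w^{\otimes m},\nu_m(\sqrt2\,r)\rangle.$$
By the Cauchy-Schwarz inequality, the series and its gradient are at most $C(1+|w|)e^{2|w|^2/3}J^{1/2}$. Therefore $|S_x|+|\nabla_wS_x|\lesssim(1+|w|)e^{|w|^2/6}J^{1/2}$, and (\ref{J}) follows.

In the second case, Fourier inversion gives
$$S_x(w,r)=C\int e^{iw\cdot y-|y|^2/2}\,h_r(y)\,dy,\qquad h_r(y)=r\,\partial_r\big[r^{s-n}f_x(y/r)\big].$$
Also $\int y^{\otimes m}e^{-|y|^2}h_r(y)\,dy=-\nu_m(1/r)$. The left hand side of (\ref{J}) is then a constant multiple of
$$\iint(1+y\cdot z)\,e^{y\cdot z-|y|^2-|z|^2}\,h_r(y)\overline{h_r(z)}\,dy\,dz=\sum_m\frac{1+m}{m!}\,|\nu_m(1/r)|^2,$$
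which is at most $CJ(1/r)$.\qed

\section{Proof of Theorem \ref{energy}}

Fix $X\in\Rn$ and $r>0$, and write $U=U(X,r)$. Let ${\mathbb P}$ be the probability measure
$$d{\mathbb P}(y)=U^{-1}r^{-\al}e^{-|y-X|^2/2r^2}d\mu(y),$$
with expectation ${\mathbb E}$. Put $Y(y)=(y-X)/r$, and let $q$ and $\Sigma$ be the mean and the covariance matrix of $Y$.

Given $x$, take $w=-Y(x)$, so that $x+rw=X$ and $Y(y)=(y-x)/r-w$. When $x$, $y$ and $w$ are held fixed, $r\partial_rY=-(Y+w)$. Differentiating under the integral sign we obtain
\begin{align*}
S_x(w,r)&=U\,{\mathbb E}\big[Y\cdot(Y+w)-\al\big]=U\big(\tr\Sigma-\al-q\cdot(Y(x)-q)\big),\\
\nabla_wS_x(w,r)&=U\,{\mathbb E}\big[\big(Y\cdot(Y+w)-\al\big)Y-(Y+w)\big]\\
&=U\big(v_0+(I-\Sigma-qq^t)\,Y(x)\big),
\end{align*}
where the vector $v_0$ does not depend on $x$. Now we average over $x$ with respect to ${\mathbb P}$. Bounding the mean square of the gradient from below by its variance, we see that the average of $|S_x|^2+|\nabla_wS_x|^2$ is at least $U^2\delta$, where
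$$\delta=\delta(X,r)=(\tr\Sigma-\al)^2+\langle\Sigma q,q\rangle+\big|(I-\Sigma-qq^t)\Sigma^{1/2}\big|^2.$$
In Lemma \ref{square} we change variables from $w$ to $X=x+rw$ and integrate first in $x$. We get
\begin{equation}\label{delta}
\int_0^\infty\!\!\int_{\Rn}r^{\al-n}\,U(X,r)^3\,\delta(X,r)\,dX\,\frac{dr}r\lesssim\int|R\mu|^2d\mu.
\end{equation}

We claim that
\begin{equation}\label{claim}
U(X,r)\,\delta(X,r)\gtrsim\sigma_\mu(X,r).
\end{equation}
Note that $U\ge U\,{\mathbb P}(|Y|\le1)\gtrsim\theta_\mu(X,r)\ge\sigma_\mu(X,r)$.

Suppose first that $|q|\ge2$. Then $(q-Y)\cdot q\ge2$ whenever $|Y|\le1$. Hence $\delta\ge\langle\Sigma q,q\rangle\ge4\,{\mathbb P}(|Y|\le1)$, and (\ref{claim}) holds.

Suppose now that $|q|<2$, and let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $\Sigma$. Since $|qq^t\Sigma^{1/2}|^2=|q|^2\langle\Sigma q,q\rangle$, we have
$$8\delta\ge\delta_0:=\Big(\sum_i\lambda_i-\al\Big)^2+\sum_i\lambda_i(1-\lambda_i)^2.$$
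As a function of the eigenvalues, $\delta_0$ is continuous and tends to infinity at infinity. It vanishes only if every $\lambda_i$ is $0$ or $1$ and their sum is $\al$. If $\al\notin\Z$ this cannot happen, so $\delta_0\gtrsim1$ and (\ref{claim}) follows.

If $\al\in\Z$, then $\delta_0\gtrsim\sum_{i>\al}\lambda_i$. This is clear when $\lambda_{\al+1}\le1/2$. Otherwise $\delta_0\gtrsim1$ by the same compactness argument, and then $\sum_i\lambda_i\le\al+\delta_0^{1/2}\lesssim\delta_0$. Let $L$ be the $\al$-plane through $X+rq$ parallel to the first $\al$ eigenvectors of $\Sigma$. Then
$$U\sum_{i>\al}\lambda_i=\frac1{r^\al}\int\Big(\frac{\dist(y,L)}r\Big)^2e^{-|y-X|^2/2r^2}d\mu(y)\gtrsim\beta_\mu(X,r)^2,$$
and (\ref{claim}) is proved in all cases.

If $x\in B(X,r/2)$, then $B(x,r/2)\subset B(X,r)$. Therefore (\ref{claim}) gives
\begin{align*}
r^\al\,U^3\delta&\gtrsim\mu(B(X,r))\,\theta_\mu(X,r)\,\sigma_\mu(X,r)\\
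&\gtrsim\int_{B(X,r/2)}\theta_\mu(x,r/2)\,\sigma_\mu(x,r/2)\,d\mu(x).
\end{align*}
Inserting this in (\ref{delta}) and integrating first in $X$, we conclude that
$$\int W_\mu\,d\mu\lesssim\int|R\mu|^2d\mu.\qed$$

\end{document}
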